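\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\scl}{s_{\mathrm{cl}}}
\newcommand{\styp}{s_{\mathrm{typ}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[A multifractal Weyl law]{A multifractal Weyl law for resonances on surfaces with hyperbolic trapped sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
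For surfaces Euclidean at infinity with a negatively curved core, we bound the number of resonances in a strip by a power given by a variational principle over the invariant measures of the trapped set. For generic metrics, we show that this power is the exact growth exponent on a half-line of widths. The exponent increases continuously with the width. It reaches the fractal Weyl exponent at half the escape rate of the measure of maximal dimension, which is strictly larger than half the classical escape rate. As an inverse result, the counting exponents determine the whole pressure function.
\end{abstract}
\maketitle

\section{Introduction}

Consider a smooth connected surface $(M,g)$ with one Euclidean end,
\[
M=M_0\sqcup M_1,\qquad M_0\simeq\R^2\setminus B(0,R_0),\qquad M_1\text{ compact},
\]
whose curvature $\cK$ is nonpositive and whose fundamental group $G$ is not abelian. We assume throughout that $M$ deformation retracts onto a compact subsurface $\Omega\subset M_1$ with strictly convex boundary, and that $\cK<0$ on $\Omega$. For an example, take a hyperbolic one-holed torus and bend its funnel into a Euclidean end with a convex warping function.

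The trapped set $\Gamma\subset S^*M$ of the geodesic flow is then a hyperbolic basic set, lying over the interior of $\Omega$. Let $J^u$ be the infinitesimal unstable Jacobian and $\cP(\beta)=\Pr_\Gamma(-\beta J^u)$ the topological pressure. The root $\delta\in(0,1)$ of $\cP$ gives the Hausdorff dimension $d_H(\Gamma)=1+2\delta$. An invariant probability measure $\mu$ on $\Gamma$ has an entropy $h_\mu$ and a Lyapunov exponent $\Lambda_\mu=\int J^ud\mu$. One thinks of $h_\mu/\Lambda_\mu$ as its unstable \emph{dimension} and of $\Lambda_\mu-h_\mu$ as its \emph{escape rate}. The smallest escape rate is the classical one, $-\cP(1)$. The largest dimension is $\delta$, and it is attained only by the equilibrium state $\mu_\delta$ of $-\delta J^u$. We set
\[
\scl=-\tfrac12\cP(1),\qquad \styp=\tfrac12(\Lambda_{\mu_\delta}-h_{\mu_\delta}).
\]
Then $\scl<\styp$, unless $J^u$ is cohomologous to a constant.

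Let $P=-\Delta_g$. The resonances are the poles of the continuation of $R(\lambda)=(P-\lambda^2)^{-1}$ from the upper half-plane to $\Re\lambda>0$. We study their number, with multiplicity, in a strip:
\[
N(r,s)=\sharp\{\lambda\text{ resonance}:\ 1\le\Re\lambda\le r,\ \Im\lambda\ge-s\}.
\]

\medskip
Fractal upper bounds of the form $N(r,s)=O(r^{1+\delta})$ go back to Sj\"ostrand \cite{Sj90}; see \cite{GLZ,SZ,NSZ}. The fractal Weyl conjecture \cite{LSZ} predicts that this order is attained in wide strips. The numerics of \cite{LSZ} also show an accumulation of resonances near $\Im\lambda=-\scl$, and this line has since been regarded as the threshold of the problem. Jakobson and Naud \cite{JN} conjectured that it is the essential spectral gap of hyperbolic surfaces. Power savings over $r^{1+\delta}$ are known for $s<\scl$. They are due to Naud \cite{Na} and Dyatlov \cite{Dy} in constant curvature, with recent improvements in \cite{Cu,So}, and to Vacossin \cite{Va} for planar obstacles; see \cite{DG} for general trapping.

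The lower bounds obtained from trace formulae are much weaker. Those of Guillop\'e and Zworski \cite{GZ}, Petkov \cite{Pe}, and Chaubet and Petkov \cite{CP} are of order $r^{1-\eps}$. So is the bound of Schenck \cite{Sc}, which covers the present geometry under a separation hypothesis on the length spectrum. In some semiclassical problems the fractal upper bound is not attained at all \cite{BFRZ}.

Our aim is to find how the growth exponent of $N(r,s)$ depends on $s$. Define
\[
m(s)=\max_\mu\ \min\Big\{\frac{h_\mu}{\Lambda_\mu},\ \frac{2(h_\mu+s)}{\Lambda_\mu}-1\Big\},\qquad
\tau(s)=\max\Big\{\frac{h_\mu}{\Lambda_\mu}:\ \Lambda_\mu-h_\mu\le2s\Big\},
\]
the second for $s\geq\scl$. The first result holds for every metric.

\begin{thm}\label{upper}
For all $s,\eps>0$ and all $r$ large enough,
\[
\sharp\{\lambda\text{ resonance}:\ |\Re\lambda-r|\le1,\ \Im\lambda\ge-s\}\le r^{m(s)+\eps}.
\]
Moreover, $m(s)<\delta$ for every $s<\styp$.
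\end{thm}

We have $m(s)<0$ exactly when $s<-\cP(1/2)$, which is the pressure gap of Nonnenmacher and Zworski \cite{NZ}. When $J^u$ is constant, $m$ is the exponent of \cite{Dy}. Otherwise the power saving continues past $\scl$. Hence, if the fractal Weyl law holds in some wide strip, only a vanishing proportion of the resonances in that strip lie near $\Im\lambda=-\scl$.

When $\scl<\styp$, we define in Section \ref{pressure} an explicit $s_1\in(\scl,\styp)$ such that $m=\tau$ on $[s_1,\infty)$. Our main result says that Theorem \ref{upper} is optimal there. Let $\mathscr G$ be the Baire space, in the $C^\infty$ topology, of metrics which equal $g$ outside $\Omega$ and are negatively curved on $\Omega$.

\begin{thm}\label{main}
For every metric in a residual subset of $\mathscr G$, we have $\scl<s_1<\styp$ and
\begin{equation}\label{law}
\limsup_{r\to\infty}\frac{\log N(r,s)}{\log r}=1+\tau(s)\qquad\text{for all }s\ge s_1.
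\end{equation}
For $\scl<s<s_1$, the left hand side is at least $1+\tau(s)$.
\end{thm}

The exponent is thus governed by the largest dimension of a measure whose escape rate is at most $2s$. It takes a whole interval of values strictly between $1$ and $1+\delta$.

\begin{cor}\label{inverse}
For the metrics of Theorem \ref{main}:

(i) The counting exponent equals $1+\delta$ if and only if $s\ge\styp$. As $s\uparrow\styp$,
\[
\delta-\tau(s)\sim\frac{2(\styp-s)^2}{(1-\delta)^2\,|\cP'(\delta)|\,\cP''(\delta)}.
\]

(ii) The counting exponents determine the function $\cP$ on $\R$. In particular they determine $d_H(\Gamma)$, the topological entropy and the classical escape rate.
\end{cor}

Part (ii) may be compared with \cite{Sc}, where $\cP(1/2)$ is recovered from the wave trace. Two questions remain open. We do not know whether \eqref{law} extends to $\scl<s<s_1$, or whether the upper limit is a limit.

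A typical decay rate, distinct from the classical one, is familiar for damped waves and damped maps \cite{Sj00,NS}. Theorem \ref{upper} is an analogue for open systems of Anantharaman's large deviation bounds \cite{An}. Its proof applies the Hilbert--Schmidt method of \cite{Dy} to a transfer matrix in the spirit of \cite{Bog}, after removing its sparse parts. The lower bound uses no trace formula. We first show that the high Taylor coefficients of the resolvent have many large singular values, by a fourth moment computation of the kind used in periodic orbit theory \cite{SR}. We then turn these singular values into resonances. This step borrows plurisubharmonicity from Christiansen \cite{Ch}, point-like potentials from Sj\"ostrand \cite{Sj09}, and the maximal volume principle from \cite{GT}.

\section{A long-time parametrix for the resolvent}\label{param}

From now on $T\to\infty$ and $\lambda$ lies in
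\[
\mathcal Z=\{T/2\le\Re\lambda\le3T,\ |\Im\lambda|\le s_*\},
\]
with $s_*$ large and fixed. A term is \emph{negligible} if it is $O(T^{-N})$ with $N$ as large as we wish. All estimates are uniform over $C^\infty$-bounded sets of metrics which are $C^2$-close to $g$.

\subsection{The universal cover}
On the universal cover $\tilde M$, write $d$ for the distance and $[p,q]$ for the geodesic segment from $p$ to $q$. Let $J(p,q)$ be the value at $q$ of the normal Jacobi field along $[p,q]$ with initial data $(0,1)$, and let $\bar J=1+J$. Fix a point $o$ in the interior of $\tilde\Omega$. For $\gamma\in G$ put $d(\gamma)=d(o,\gamma o)$ and $J(\gamma)=\bar J(o,\gamma o)$.

The set $\tilde\Omega$ is convex and has pinched negative curvature. We use the standard distortion estimates \cite{KH}, for points within bounded distance of $\tilde\Omega$. We have $e^{d/C}\lesssim\bar J\lesssim e^{Cd}$. Moving the endpoints by bounded amounts changes $\bar J$ by a bounded factor. Finally,
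\begin{equation}\label{dist}
\bar J(p,q)\asymp\bar J(p,z)\bar J(z,q)\quad\text{if $z$ is within bounded distance of }[p,q].
\end{equation}

\begin{lem}\label{poly}
For $d(p,q)\geq1$, all derivatives in $(p,q)$ of $d$, of $\log J$, and of the point dividing $[p,q]$ in a given ratio are $O(d^C)$, where $C$ depends on the order. Derivatives of $d$ involving both $p$ and $q$ are $O(d^C/J)$. The first assertion includes derivatives with respect to a conformal factor, each one in a direction $\phi$ costing a $C^k$ norm of $\phi$.
\end{lem}

\begin{proof}
Differentiate the geodesic equation. Each derivative of the geodesic solves a Jacobi equation with prescribed boundary values. The right hand side is polynomial in the lower derivatives and in the derivatives of the curvature. Since $\cK\le0$, the Dirichlet Green function $\mathcal G$ of $-\partial_t^2-\cK$ on $[0,d]$ satisfies $0\le\mathcal G\le d$. The bounds for the geodesic and its length follow by induction.

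A variation $\dot\cK$ of the coefficient changes $\log J$ by $-\int\mathcal G(t,t)\dot\cK(t)\,dt$ and changes $\mathcal G$ by $\mathcal G\dot\cK\mathcal G$. This gives the bounds for $\log J$. Finally,
\begin{equation}\label{mixed}
d_pd_q\,d(p,q)=-n_p\otimes n_q/J(p,q),
\end{equation}
where $n$ is a parallel unit conormal along $[p,q]$.
\end{proof}

As in \cite{Be}, we use Hadamard's parametrix on $\tilde M$ \cite[\S17.4]{Ho}:
\[
\mathsf G_\lambda=\sum_{k\le N}u_kF_k(d,\lambda),\qquad (P-\lambda^2)\mathsf G_\lambda(\cdot,q)=\delta_q+(Pu_N)F_N .
\]
Here $F_k$ is the Euclidean kernel of $k!(-\Delta-\lambda^2)^{-k-1}$, $u_0=(J/d)^{-1/2}$, and $u_k/u_0$ is a weighted average of $\Delta u_{k-1}/u_0$ along $[p,q]$. By Lemma \ref{poly}, all derivatives of $u_k/u_0$ grow polynomially in $d$. So the remainder is negligible for $d=O(\log T)$, and for $d$ bounded below,
\begin{equation}\label{had}
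\mathsf G_\lambda=\lambda^{-1/2}J^{-1/2}e^{i\lambda d}\,a,\qquad a=a_0+O(\lambda^{-1}(1+d)^C).
\end{equation}
Here $a_0\neq0$ is a constant. The amplitude $a$ is holomorphic for $|\arg\lambda|<\pi/4$, and the estimate can be differentiated.

\subsection{A closed equation}
Let $B_j=M_1\cup\{|x|\le R_0+j\}$. Let $\cB\subset G$ contain a large fixed ball and be contained in $\{d(\gamma)\le L\log T\}$. Write $\partial\cB$ for the set of elements within a suitable bounded distance of both $\cB$ and its complement.

\begin{prop}\label{closed}
There are holomorphic families $A(\lambda)$, $E(\lambda)$, $\lambda\in\mathcal Z$, of Hilbert--Schmidt operators on $L^2(B_3)$ such that
\[
(1+A)R\,1_{B_1}=E\,1_{B_1}.
\]
The kernel of $E\,1_{B_1}$ is $\sum_{\gamma\in\cB}\mathsf G_\lambda(\gamma z,y)$, up to cutoffs on the terms with $\gamma\in\partial\cB$. Up to a negligible Hilbert--Schmidt error, $A=\sum_{\gamma\in\partial\cB}A_\gamma$. Here $A_\gamma$ is the projection to $M\times M$ of a kernel
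\[
T^{1/2}J(\gamma)^{-1/2}e^{i\lambda d(y,\gamma z)}a_\gamma(y,z,\lambda),
\]
where $a_\gamma$ is supported in a fixed compact set and all its derivatives are $T^{o(1)}$.
\end{prop}

\begin{proof}
Choose $\chi_0\in C_c^\infty(\tilde M)$ whose translates add up to the lift of a function equal to $1$ on $B_4$ and supported in $B_5$. Put $\chi=\sum_{\gamma\in\cB}\chi_0\circ\gamma^{-1}$. Let $u=R\phi$ with $\phi$ supported in $B_1$, and let $y\in\operatorname{supp}\chi_0$ lie over $B_3$. Green's formula on $\tilde M$ gives
\[
\int\phi\,\chi\,\mathsf G_\lambda(\cdot,y)=u(y)+\int u\,[P,\chi]\mathsf G_\lambda(\cdot,y)+\int u\,\chi\,(Pu_N)F_N .
\]
Multiply by $\chi_0(y)$ and sum over the lifts of a point of $B_3$. The left hand side defines $E$.

Since $u$ is outgoing, $\kappa u=R_0(\lambda)[P,\kappa]u$, where $R_0$ is the free resolvent and $\kappa$ is $0$ near $B_1$ and $1$ outside $B_2$. Thus, at a positive distance from $B_2$,
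\[
u(z)=\int_{B_2}e^{i\lambda|z-z'|}b(z,z',\lambda)u(z')\,dz'
\]
with a symbol $b$. Split the last two integrals by a cutoff which is $1$ near $B_2$ and supported in the interior of $B_3$, and insert this formula in the outer parts. This defines $A$.

The outer part of the commutator term has phase $d(z,y)+|z-z'|$. On the support of $d\chi$, either $z$ is at a definite distance from the convex set $\tilde B_3\ni y$, or $[y,z]$ is long and has visited $\tilde\Omega$. In both cases $[y,z]$ points outward at $z$. The radial derivative of the phase is therefore bounded below, and the outer part is negligible. The inner part involves only $\partial\cB$, and \eqref{had} gives its form.
\end{proof}

We record two consequences, for a large constant $C_0$. First take
\begin{equation}\label{ehr}
\cB=\{\gamma:J(\gamma)\le T\}.
\end{equation}
Then $\|A\|_\HS,\|E\|_\HS\le T^C$ on $\mathcal Z$, and $\|A\|_\HS\le1/2$ for $\Im\lambda\ge C_0-1$. Splitting $A$ into a finite rank part and a part of norm at most $1/2$, we find that away from the poles
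\begin{equation}\label{lowrank}
1_{B_1}R(\lambda)1_{B_1}=(\text{rank}\le T^C)+(\text{norm}\le T^C).
\end{equation}
Next take $\cB=\{d(\gamma)\le L\log T\}$ with $L$ large. For $\Im\lambda\ge C_0-1$ the terms of $\partial\cB$ are negligible. So, up to a negligible operator on $L^2(\Omega)$,
\begin{equation}\label{series}
R(\lambda)(x,y)=\sum_{d(\gamma)\le L\log T}\mathsf G_\lambda(x,\gamma y).
\end{equation}

We also use two standard facts \cite[Chapter 4 and Appendix C]{DZ}. In a disc, $R(\lambda)$ is the sum of a holomorphic term and of $X(\lambda-\mathsf N)^{-1}Y$, where $\mathsf N$ is a finite matrix whose eigenvalues are the resonances in the disc, with their multiplicities. By Gohberg--Sigal theory, $\det_2(1+A)$ vanishes at each resonance to at least its multiplicity.

\section{The topological pressure}\label{pressure}

We refer to \cite{BR,KH,PPS} for the following facts. The function $\cP(\beta)=\max_\mu(h_\mu-\beta\Lambda_\mu)$ is analytic, and $\cP''>0$ unless $J^u$ is cohomologous to a constant. The maximum is attained at a unique measure $\mu_\beta$, which is ergodic and has positive entropy. Its exponent is $\Lambda=-\cP'(\beta)$ and its entropy is $h=\cP(\beta)+\beta\Lambda$. For all $\beta\in\R$ and $\eps>0$,
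\begin{equation}\label{count}
\sum_{|d(\gamma)-\ell|\le1}J(\gamma)^{-\beta}\le C_{\beta,\eps}\,e^{(\cP(\beta)+\eps)\ell}.
\end{equation}

Put $D(\beta)=h/\Lambda$ and $s(\beta)=(\Lambda-h)/2$. Then $\beta-D=-\cP/\Lambda\geq0$ on $[\delta,1]$, and
\begin{equation}\label{deriv}
s'(\beta)=-\tfrac12(1-\beta)\cP'',\qquad D'(\beta)=-(\beta-D)\cP''/\Lambda .
\end{equation}
Assume $\cP''>0$. On $[\delta,1]$, the function $s(\beta)$ decreases from $\styp$ to $\scl$, and $2\beta-D(\beta)$ increases from $\delta<1$ to a value larger than $1$. We define $\beta_1\in(\delta,1)$ and $s_1$ by
\[
2\beta_1=1+D(\beta_1),\qquad s_1=s(\beta_1).
\]

\begin{lem}\label{variational}
For $\delta\le\beta<1$ we have $\tau(s(\beta))=D(\beta)$. Moreover $m=\tau$ on $[s_1,\infty)$, and $\tau=\delta$ on $[\styp,\infty)$.
\end{lem}

\begin{proof}
Let $s=s(\beta)$. Every $\mu$ satisfies $h_\mu\le h+\beta(\Lambda_\mu-\Lambda)$. If $\Lambda_\mu\le\Lambda$, this gives
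\[
h_\mu-D\Lambda_\mu\le(\beta-D)(\Lambda_\mu-\Lambda)\le0 .
\]
If $\Lambda_\mu>\Lambda$, it gives $\Lambda_\mu-h_\mu>2s$. Hence $\tau(s)=D$. In the second case it also gives
\[
2(h_\mu+s)-(1+D)\Lambda_\mu\le(2\beta-1-D)(\Lambda_\mu-\Lambda),
\]
which is nonpositive for $\beta\le\beta_1$. So $m(s)\le D$ for such $\beta$. The inequalities $\tau\le m\le\delta$ follow from the definitions, and they complete the proof.
\end{proof}

For $s<\styp$, the second term in the definition of $m(s)$ is smaller than $\delta$ at $\mu_\delta$, and the first is smaller than $\delta$ at every other measure. This proves the last assertion of Theorem \ref{upper}.

\section{Counting scattering poles}

\subsection{Proof of Theorem \ref{upper}}
Take $T=r$ and $\cB$ as in \eqref{ehr}, so that $J(\gamma)\asymp T$ on $\partial\cB$. Let $\lambda\in\mathcal Z$ with $\Im\lambda\geq-s$. In this proof, the constants in $T^{C\eps}$ do not depend on $\eps$.

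By Lemma \ref{poly}, all derivatives of
\[
\lambda\big(d(y,\gamma z)-d(y,\gamma o)-d(o,\gamma z)+d(\gamma)\big)
\]
are $T^{o(1)}$. Absorb this phase in the amplitude, expand the amplitude in a Fourier series in local charts, and truncate at frequency $T^\eps$. Up to a negligible error,
\[
A_\gamma=e^{sd(\gamma)}\sum_{j\le T^{C\eps}}u_{\gamma j}\otimes v_{\gamma j}.
\]
In a chart, each $u_{\gamma j}$ and $v_{\gamma j}$ has the form $b\,e^{i\Re\lambda\,d(\cdot,p)}$, with $\|b\|_{C^1}\le T^{C\eps}$ and $p$ at distance comparable to $\log T$.

Since $\cK\le0$, the Laplacian of $d(\cdot,p)+d(\cdot,p')$ is at least $c/\log T$. In isothermal coordinates, on each square of side $T^{-\eps}$, one of its two pure second derivatives is therefore at least $c/\log T$. Van der Corput's lemma gives
\[
\Big|\int u_{\gamma j}v_{\gamma'j'}\Big|\le T^{-1/2+C\eps}.
\]
Thus $A=UV$ up to a negligible error, where $\|U\|_\HS,\|V\|_\HS\le T^C$, and $\mathsf M=VU$ is a finite matrix with
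\begin{equation}\label{entries}
|\mathsf M_{\gamma j,\gamma'j'}|\le T^{-1/2+C\eps}e^{s(d(\gamma)+d(\gamma'))/2}.
\end{equation}

Let $n_\ell$ be the number of $\gamma\in\partial\cB$ with $\lfloor d(\gamma)\rfloor=\ell$, and put $x=m(s)+\eps$. For $T$ large,
\begin{equation}\label{types}
\min\{n_\ell,\ n_\ell^2e^{2s\ell}/T\}\le T^{x}\quad\text{for all }\ell.
\end{equation}
Indeed, along any sequence with $n_\ell>0$ and $\ell^{-1}\log T\to\Lambda$, \eqref{count} and Legendre duality give
\[
\limsup\ell^{-1}\log n_\ell\le\inf_\beta(\cP(\beta)+\beta\Lambda)=\max\{h_\mu:\Lambda_\mu=\Lambda\}.
\]

The rows and columns of $\mathsf M$ belonging to lengths $\ell$ with $n_\ell\le T^x$ form a matrix of rank at most $T^{x+C\eps}$. By \eqref{entries} and \eqref{types}, the rest has squared Hilbert--Schmidt norm at most $T^{x+C\eps}$. So, with a larger $C$,
\[
\mathsf M=(\text{rank}\le T^{x+C\eps})+(\text{norm}\le T^{-\eps}).
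\]
Choose an even integer $p$, large in terms of $\eps$, and then choose $N$ large. Up to a negligible error in trace norm, $A^p=U\mathsf M^{p-1}V$. This is the sum of an operator of rank at most $pT^{x+C\eps}$ and norm at most $T^{Cp}$, and of an operator of trace norm $o(1)$.

If $m(s)<0$ and $\eps$ is small, the first part vanishes and there is no resonance. Otherwise,
\[
\log|\det(1-A^p)|\le T^{m(s)+C\eps}.
\]
This determinant is holomorphic, vanishes at the resonances to at least their multiplicity, and is bounded below in modulus on $\Im\lambda=C_0$. Apply the estimate with $s+\eps$ in place of $s$, and use Jensen's formula in boundedly many discs centered on $\Im\lambda=C_0$. Since $m$ is Lipschitz, the theorem follows. \qed

\subsection{Proof of Theorem \ref{main}}
Fix a small disc $O\subset\Omega$ centered at $o$, and $\psi\in C_c^\infty(O;[0,1])$ equal to $1$ near $o$. For $s>0$, put $r_s=C_0+s$ and consider the Taylor coefficients
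\[
F_n(\omega)=\frac{r_s^{\,n}}{n!}\,\psi\,\partial_\lambda^nR(\omega+iC_0)\,\psi .
\]
Write $\mathsf n(F,a)$ for the number of singular values of $F$ larger than $a$. The next two propositions are proved in Sections \ref{proofA} and \ref{proofB}.

\begin{prop}\label{propA}
Let $0<s<s'$ and $k_0\in\mathbb N$. There are $A_*,c>0$ with the following property. For $T$ large, $n\geq1$ and any $1$-separated set $\mathcal T\subset[T,2T]$, there is a real $V\in C_c^\infty(O)$ with $\|V\|_{C^{k_0}}\le T^{-1}$ such that the metric $(1+V)g$ has at least
\[
\frac cn\sum_{\omega\in\mathcal T}\mathsf n(F_n(\omega),T^{A_*})-1
\]
resonances in $\{T/2<\Re\lambda<3T,\ \Im\lambda>-s'\}$. The same $A_*$ and $c$ work on a $C^2$ neighborhood of $g$, and the threshold for $T$ is uniform on its $C^\infty$-bounded subsets.
\end{prop}

\begin{prop}\label{propB}
Let $\beta\in[\delta,1]$, $s>s(\beta)$, $x<D(\beta)$ and $A_*>0$. For $T$ large there are $n=O(\log T)$, a $1$-separated set $\mathcal T\subset[T,2T]$, and real functions $f_T$ supported in $\Omega$ and tending to $0$ in $C^\infty$, such that the metric $e^{f_T}g$ satisfies
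\[
\sum_{\omega\in\mathcal T}\mathsf n(F_n(\omega),T^{A_*})\ge T^{1+x}.
\]
\end{prop}

For positive rationals $s',x,r_0$, let $\mathscr U\subset\mathscr G$ be the set of metrics having, for some $r>r_0$, more than $r^{1+x}$ resonances in $\{1<\Re\lambda<r,\ \Im\lambda>-s'\}$. It is open, because resonances depend continuously on the metric. By the two propositions, $\overline{\mathscr U}$ contains every metric for which some $\beta\in[\delta,1]$ satisfies $s(\beta)<s'$ and $D(\beta)>x$.

Remove from $\mathscr G$ the countably many nowhere dense sets $\overline{\mathscr U}\setminus\mathscr U$. Remove also the metrics for which two fixed distinct simple closed geodesics have the same Lyapunov exponent. These form a closed set with empty interior, since a conformal factor vanishing on both geodesics to second order can change the curvature along one of them only.

The remaining metrics have $\cP''>0$. By Lemma \ref{variational} and the continuity of $s(\beta)$ and $D(\beta)$, their counting exponent is at least $1+\tau(s)$ for every $s>\scl$. For $s\geq s_1$, the reverse inequality follows from Theorem \ref{upper} and Lemma \ref{variational}. \qed

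\subsection{The pressure function as a scattering invariant}
We prove Corollary \ref{inverse}. Part (i) follows from the two theorems and a Taylor expansion of \eqref{deriv} at $\beta=\delta$. In particular, the counting exponents determine $\delta$, $\styp$, and the germ of $\tau$ to the left of $\styp$. The formulae
\[
\Lambda=\frac{2s}{1-\tau(s)},\qquad h=\tau(s)\Lambda
\]
then give an arc of the curve $\beta\mapsto(\Lambda,h)$. The slope of this arc is $\beta$, and $\cP(\beta)=h-\beta\Lambda$. So $\cP$ is known on an interval, and hence everywhere by analyticity. \qed

\section{Proof of Proposition \ref{propA}}\label{proofA}

For a compact operator $F$ with singular values $\sigma_j(F)$, put
\[
\cL(F)=\sum_j\log^+\sigma_j(F)=\max_{k\ge0}\log\|{\wedge^k}F\|.
\]
For complex $V\in C_c^\infty(O)$, let $u_V(\lambda)=\sum\log^+|z_j|$, where the $z_j$ are the eigenvalues of $\lambda^2VR(\lambda)$ on $L^2(O)$. We remove the diagonal singularity of $R$ by setting
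\[
R^0=(P+1)^{-1}+(\lambda^2+1)(P+1)^{-2},\qquad S=R-R^0.
\]
Then $S$ is locally of trace class. Its kernel is continuous and symmetric, and $(P-\lambda^2)S=O(T^4)$ pointwise in each variable. By \eqref{lowrank} and interior elliptic estimates in both variables,
\begin{equation}\label{Slow}
S|_{\overline O\times\overline O}=(\text{kernel of rank}\le T^C)+(\text{kernel bounded by }T^C).
\end{equation}

\subsection{From singular values to eigenvalues}

\begin{lem}\label{maxvol}
Given $k_0$ and $A_0$, there is $A_1$ with the following property. For $T$ large and each $\lambda\in\mathcal Z$ which is not a resonance, there is a complex $V\in C_c^\infty(O)$ with
\[
\|V\|_{C^{k_0}}\le T^{-A_0},\qquad u_V(\lambda)\ge\cL(T^{-A_1}\psi R(\lambda)\psi).
\]
\end{lem}

\begin{proof}
Let $\varrho$ be a smooth defining function of $O$, and let $w=\varrho^{k_0+2}$. Put $\eta=T^{-A'}$ with $A'$ large; the exponents $C$ below do not depend on $A'$. Let $\mathsf S=\eta\,wSw$. Among the finite sets $I=\{x_1,\dots,x_k\}\subset O$ with $0\le k\le\eta^{-1/3}$, choose one which maximizes $|\det\mathsf S_I|$, where $\mathsf S_I=(\mathsf S(x_\mu,x_\nu))$. The empty determinant is $1$. Define
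\[
L(x)=\mathsf S_I^{-1}\mathsf S(I,x)\in\mathbb C^k,\qquad \mathsf S'(x,y)=\mathsf S(x,y)-L(x)^{t}\mathsf S_IL(y).
\]

Removing one or two points from $I$ shows that the principal minors of $\mathsf S_I^{-1}$ of orders $1$ and $2$ have modulus at most $1$. Since this matrix is symmetric, all its entries are bounded by $2$. So every singular value of $\mathsf S_I$ is at least $1/(2k)$. By \eqref{Slow}, either $k\le T^C$ or $1/(2k)\le k\eta T^C$. The second case is impossible for $A'$ large.

We may therefore also add one or two points to $I$, and the same argument gives $|\mathsf S'|\le2$. Replacing $x_\nu$ by $x$ multiplies the determinant by $(\mathsf S_I^{-1})_{\nu\nu}\mathsf S'(x,x)+L_\nu(x)^2$, so $|L_\nu|\le2$. It follows that $\sigma_j(\mathsf S)\le Ck\,\sigma_j(\mathsf S_I)$ for $j\le k$, and that $\sigma_j(\mathsf S)\le C$ for $j>k$. Hence, for a suitable $A_1$,
\begin{equation}\label{vol}
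\cL(T^{-A_1}\psi R\psi)\le\log|\det(2k\,\mathsf S_I)|.
\end{equation}
If $k=0$, the left hand side vanishes and we take $V=0$.

The functions $L_\nu/w$ and $\mathsf S'(\cdot,y)/w$ solve the Helmholtz equation with right hand side $O(T^C)$. Interior estimates give $|\nabla L_\nu|,|\nabla_x\mathsf S'|\le T^C/\varrho$. Moreover $L_\nu(x_\mu)=\delta_{\mu\nu}$ and $\mathsf S'(x_\mu,y)=0$.

Let $\phi_\nu\ge0$ be bumps of mass $1$, centered at $x_\nu$ and of radius $T^{-C'}\varrho(x_\nu)$, with $C'$ large. Put
\[
U=16k\sum_\nu\phi_\nu,\qquad V=-\lambda^{-2}\eta\,w^2U .
\]
The weight $w^2$ absorbs the negative powers of $\varrho(x_\nu)$, so $\|V\|_{C^{k_0}}\le\eta T^C\le T^{-A_0}$ for $A'$ large. The nonzero eigenvalues of $-\lambda^2VR$ are those of
\[
U^{1/2}L^t\mathsf S_ILU^{1/2}+Q,\qquad Q=U^{1/2}(\mathsf S'+\eta\,wR^0w)U^{1/2}.
\]
Our choices give $\|Q\|=o(1)$. They also give, in norm and uniformly for $|\zeta|\le1$,
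\[
H(\zeta):=LU^{1/2}(1+\zeta Q)^{-1}U^{1/2}L^t=16k\,(1+o(1)).
\]
The zeros of $\det(1+\zeta\mathsf S_IH(\zeta))$ in the unit disc are the $1/z_j$ with $|z_j|>1$. For $|\zeta|=1$ the modulus of this determinant is
\[
|\det\mathsf S_I|\,|\det(\mathsf S_I^{-1}+\zeta H)|\ge|\det(2k\,\mathsf S_I)|.
\]
Jensen's formula and \eqref{vol} conclude the proof.
\end{proof}

\subsection{Jensen sums}
Let $\lambda_0=\omega+iC_0$ and $\mathbb D=\{|\lambda-\lambda_0|<r_{s'}\}$. Let $b$ be the Blaschke product of the resonances in $\mathbb D$. For complex $V$ with $\|V\|_\infty\le T^{-C_1}$, where $C_1$ is large, define
\[
\mathscr D_V(\lambda)=\det\big((1-\lambda^2VR^0)^{-1}(1-\lambda^2VR)\big).
\]
Then $b\mathscr D_V$ is holomorphic in $\mathbb D$. For real $V$, its zeros are the resonances of $(1+V)g$, whose Laplacian is $(1+V)^{-1}P$. Summing over these zeros $\lambda_j$, we set
\[
\cI_\omega(V)=\sum_j\log\frac{r_{s'}}{|\lambda_j-\lambda_0|}=\cI_\omega(0)+\langle\log|\mathscr D_V|\rangle-\log|\mathscr D_V(\lambda_0)|,
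\]
where $\langle\cdot\rangle$ is the mean over $\partial\mathbb D$. Since $\mathscr D_V(\lambda_0)\ne0$, the function $\cI_\omega$ is nonnegative and plurisubharmonic in $V$.

By Proposition \ref{closed}, the $\lambda_j$ are among the zeros of $\det_2(1+A-\lambda^2EV)$. With the choice \eqref{ehr}, this determinant is at most $\exp(T^C)$ in modulus, and it is bounded below at $\lambda_0$. Increasing $C_1$, we get
\begin{equation}\label{apriori}
0\le\cI_\omega(V)\le T^{C_1}.
\end{equation}

Let $A_0=2C_1+5$, and write $\E_\zeta$ for the mean over $|\zeta|=1$. Define
\[
\mathcal M_\omega=\sup\{\E_\zeta\,\cI_\omega(\zeta V):\ \|V\|_{C^{k_0}}\le T^{-A_0}\}\ \geq\ \cI_\omega(0).
\]
For such $V$ we have $u_V=\E_\zeta\log|\mathscr D_{\zeta V}|\geq0$ and $u_V(\lambda_0)=0$. Hence $\langle u_V\rangle\le\mathcal M_\omega$. The function $u_V+\log|b|$ is subharmonic, so Poisson's inequality and Lemma \ref{maxvol} give
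\[
\cL(T^{-A_1}\psi R(\lambda)\psi)\le C\mathcal M_\omega-\log|b(\lambda)|\qquad\text{for }|\lambda-\lambda_0|=r_s .
\]
The mean of $-\log|b|$ on this circle is at most $\cI_\omega(0)$. Writing $F(z)=T^{-A_1}\psi R(\lambda_0+r_sz)\psi$, we obtain
\begin{equation}\label{circle}
\E_z\,\cL(F(z))\le C\mathcal M_\omega .
\end{equation}

\subsection{Taylor coefficients}
Let $Z_\zeta$ be the shift matrix of size $n+1$ with the entry $\zeta$ added in the corner, so that $Z_\zeta^{n+1}=\zeta$. The operator $F(Z_\zeta)$, acting on $L^2\otimes\mathbb C^{n+1}$, is meromorphic in $\zeta$. Its singular part factors through $(1\otimes Z_\zeta-\mathsf N\otimes1)^{-1}$, where the eigenvalues $z_j$ of $\mathsf N$ are the rescaled resonances in the unit disc. So every minor of $F(Z_\zeta)$ becomes holomorphic after multiplication by $\prod(\zeta-z_j^{n+1})$. It follows that $\cL(F(Z_\zeta))$ becomes subharmonic after adding the logarithm of the modulus of the Blaschke product with zeros $z_j^{n+1}$.

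For $|\zeta|=1$, the matrix $Z_\zeta$ is unitary and $\cL(F(Z_\zeta))=\sum_{z^{n+1}=\zeta}\cL(F(z))$. For $\zeta=0$, the corner block of $F(Z_0)$ is $T^{-A_1}F_n(\omega)$. By \eqref{circle},
\[
\cL(T^{-A_1}F_n(\omega))\le(n+1)\big(\E_z\,\cL(F(z))+\cI_\omega(0)\big)\le Cn\,\mathcal M_\omega .
\]
With $A_*=A_1+1$, this gives $\mathcal M_\omega\ge c\,n^{-1}\mathsf n(F_n(\omega),T^{A_*})$.

\subsection{A real perturbation}
For each $\omega\in\mathcal T$, choose $V_\omega$ achieving at least $\mathcal M_\omega/2$. Let $V=\sum\zeta_\omega V_\omega$, with independent uniform $\zeta_\omega$ on the unit circle. By plurisubharmonicity, the mean of $\cI_\omega(V)$ is at least $\E_\zeta\cI_\omega(\zeta V_\omega)$. So some choice of the $\zeta_\omega$ gives
\[
\cI(V):=\sum_\omega\cI_\omega(V)\geq\tfrac12\sum_\omega\mathcal M_\omega .
\]

The function $z\mapsto\cI(\Re V+z\Im V)$ is subharmonic for $|z|\le T^{C_1+2}$, and it is $O(T^{C_1+1})$ by \eqref{apriori}. In the upper half-disc, the semicircle has harmonic measure $O(T^{-C_1-2})$ as seen from $i$. Hence there is a real $z$ for which $V'=\Re V+z\Im V$ satisfies $\cI(V')\ge\cI(V)-o(1)$. We also have $\|V'\|_{C^{k_0}}\le T^{-1}$.

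The resonances of $(1+V')g$ lie in $\Im\lambda\le0$. Each one therefore contributes $O(1)$ to $\cI_\omega(V')$, and it does so for boundedly many $\omega$. This proves Proposition \ref{propA}. \qed

\section{Geodesic segments near the trapped set}

\subsection{Selecting an invariant measure}
A conformal perturbation only sees functions on $M$. We need to know that such functions suffice to single out the Lyapunov exponent of $\mu_\beta$. Let $\iota$ denote time reversal.

\begin{lem}\label{proj}
A real signed measure on $\Gamma$ which is invariant under the flow and under $\iota$, and whose projection to $M$ vanishes, is zero.
\end{lem}

\begin{proof}
Suppose not. Over some small convex disc, the measure is an integral of arclength measures of unoriented chords against a signed measure $\nu\ne0$. Moreover $\int(\int_cf)\,d\nu(c)=0$ for every test function $f$ in the disc.

The chords form a surface. At $|\nu|$-almost every chord $c_0$, we have $r^{-3}|\nu|(B_r)\to\infty$, and one sign of $\nu$ has density one. Fix such a $c_0$, where we may assume that the sign is positive. Choose $r_j\to0$ at which $r^{-3}|\nu|(B_r)$ is at least as large as at all larger radii. Dilate $\nu$ about $c_0$ by $1/r_j$ and divide by $|\nu|(B_{r_j})$. A subsequence converges to a positive measure $\nu_\infty\ne0$ on $\R^2$, with $\nu_\infty(B_L)\le L^3$ for $L\geq1$.

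Use Fermi coordinates along $c_0$. Take $f=a(x_1)b(x_2/r_j)$, cut off at a fixed distance from $c_0$, where $a$ is supported in a short interval and $\hat b\in C_c^\infty(0,\infty)$. On a chord at distance $\Delta$ from $c_0$ we have $x_2=\Delta\,y(t)$, where $y$ has bounded derivatives and $|y|+|y'|\geq c$. All primitives of $b$ can be taken rapidly decreasing, so integration by parts gives $\int_cf=O((1+\Delta/r_j)^{-\infty})$. Passing to the limit,
\[
\iint a(t)\,b(\langle z,e(t)\rangle)\,dt\,d\nu_\infty(z)=0,
\]
where the two components of $e$ are independent Jacobi fields along $c_0$. The map $(t,\xi)\mapsto\xi e(t)$, $\xi>0$, is a diffeomorphism onto an open cone. So $\hat\nu_\infty$ vanishes on an open double cone.

We now use two results from \cite[Lemma 8.4.17 and Theorem 8.5.6]{Ho}. The analytic wavefront set of a tempered distribution contains only limit directions of the support of its Fourier transform. It also contains every exterior normal to the support of the distribution. Hence no linear form in our cone has a local maximum on $\operatorname{supp}\nu_\infty$.

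On the other hand, $\Gamma$ is transversally a product of two dynamically defined Cantor sets. By bounded distortion \cite[Chapter 4]{PT}, the trapped chords in $B_{2r}$ lie in a cylinder set of diameter $O(r)$, whose distance to the other trapped chords is at least $r/C$. So $\operatorname{supp}\nu_\infty$ has a nonempty compact relatively open subset. Every linear form has a maximum on this subset, which is a contradiction.
\end{proof}

\begin{lem}\label{select}
Let $h,\Lambda$ be the entropy and exponent of $\mu_\beta$, and let $\eps>0$. There is a smooth real function $W$, supported in the interior of $\Omega$, with the following properties.

(i) Every geodesic segment $c$ in $\Omega$, of length $|c|$, satisfies
\[
\big|\log\bar J(c)-\Lambda|c|\big|\le\int_cW+\eps|c|+C .
\]

(ii) For $t$ large, at least $e^{(h-\eps)t}$ elements $\gamma$ satisfy $|d(\gamma)-t|\le C$ and $\int_{[o,\gamma o]}W\le2\eps t$.
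\end{lem}

\begin{proof}
Let $\Theta$ be the absolute value of the difference between $\Lambda$ and the average of $J^u$ over a long fixed time, and let $\Theta'=\Theta+\Theta\circ\iota$. Then $\int\Theta'd\mu\geq|\Lambda_\mu-\Lambda|$ for every invariant $\mu$. Both $\mu_\beta$ and $\iota_*\mu_\beta$ are ergodic with exponent $\Lambda$, so we can arrange that $\int\Theta'd\mu_\beta\le\eps/2$.

By Lemma \ref{proj} and the Hahn--Banach theorem, functions on $M$, coboundaries and $\iota$-odd functions span a dense subspace of $C(\Gamma)$. Approximate $\Theta'$ in this way, symmetrize under $\iota$, and add a small constant. We obtain $W$ such that
\[
\int W\,d\mu_\beta\le\eps,\qquad\int W\,d\mu\ge|\Lambda_\mu-\Lambda|\quad\text{for all }\mu.
\]
Limits of empirical measures of long segments in $\Omega$ are invariant measures on $\Gamma$, which gives (i).

For (ii), consider the points of $\Gamma$ at which the average of $W$ up to time $t$ is at most $3\eps/2$. They have $\mu_\beta$-measure close to $1$. By Katok's entropy formula \cite{Ka}, at least $e^{(h-\eps/2)t}$ Bowen balls of a small fixed radius are needed to cover them. Each of their orbit segments has a lift within bounded distance of some $[o,\gamma o]$, and the two are exponentially close away from their ends. Each $\gamma$ accounts for boundedly many Bowen balls.
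\end{proof}

\subsection{Pairs of geodesics}
Let $c_0>0$ be a lower bound for $d(x,\gamma x')$ over $x,x'\in O$ and $\gamma\neq1$. All points below lie in $\tilde\Omega$, at mutual distances $O(\log T)$.

\begin{lem}\label{cross}
There is $c_1>0$ with the following properties. Let $d(p_1,p_2)\ge c_0$ and $\varphi=d(p_1,\cdot)-d(p_2,\cdot)$. Suppose that $|\varphi(q)|\le c_1$, and let $z$ be the point of $[p_1,p_2]$ nearest to $q$.

(i) We have $|\nabla\varphi(q)|\ge c/\bar J(z,q)$ and $|\partial^\alpha\varphi(q)|\le T^{o(1)}/\bar J(z,q)$ for $\alpha\ne0$.

(ii) Let $z'$ be the point of a segment $[q,q']$ nearest to $z$. If $z'$ is at distance at least $C$ from $z$, $q$ and $q'$, then $|\varphi(q)-\varphi(q')|\ge c/J(z,z')$.
\end{lem}

\begin{proof}
By comparison with constant negative curvature, $z$ is at distance at least $c_1$ from $p_1$ and $p_2$ if $c_1$ is small. Part (i) is then clear when $d(z,q)\le1$.

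Otherwise, \eqref{mixed} shows that $[p_1,p_2]$ is seen from $q$ under the angle $\int\sin\theta_p\,J(p,q)^{-1}dp$. Here $\theta_p$ is the angle between $[p,q]$ and $[p_1,p_2]$. The points $p$ near $z$ give the lower bound. For the upper bounds, write $\varphi$ as an integral of $-\partial_pd(p,\cdot)$ along $[p_1,p_2]$, and use Lemma \ref{poly} and \eqref{dist}.

In (ii), the two segments are far apart, so the projection of $[q,q']$ on $[p_1,p_2]$ has small diameter. They therefore have a common perpendicular with interior feet, one close to $z$ and the other within bounded distance of $z'$. Hence the complete geodesics containing them are disjoint. By \eqref{mixed},
\[
\varphi(q)-\varphi(q')=\pm\int_{[p_1,p_2]}\int_{[q,q']}\frac{\sin\theta_p\sin\theta_{q''}}{J(p,q'')}\,dq''dp,
\]
and the integrand has constant sign. Neighborhoods of the two feet give the lower bound.
\end{proof}

From now on, $\rho=\exp(-\sqrt{\log T})$. A segment issuing from $O$ \emph{represents} $\gamma$ if its lift ends within a fixed distance of $\gamma o$.

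\begin{lem}\label{shadow}
Let $X\subset\Omega$ be a union of $O(\log T)$ unit geodesic segments. The geodesic segments in $\Omega$ of length $O(\log T)$ which issue from $O$ and stay within $C\rho$ of $X$ represent $T^{o(1)}$ elements of $G$ in all.
\end{lem}

\begin{proof}
Each unit piece of such a segment is within $C\rho$ of one of the segments of $X$ on a set of length at least $c/\log T$. The two are then $\rho^{1/2}$-close in phase space, up to orientation. Their extensions therefore stay within distance $1$ in $\tilde M$ for a time $c\sqrt{\log T}$.

So, once the lift is known up to a bounded error at some time, there are $O(\log T)$ possibilities for the next interval of time $c\sqrt{\log T}$. The total is at most $(C\log T)^{C\sqrt{\log T}}=T^{o(1)}$.
\end{proof}

\section{Proof of Proposition \ref{propB}}\label{proofB}

Write $h,\Lambda,D$ for the entropy, exponent and dimension of $\mu_\beta$. We take the radius of $O$ much smaller than $c_1$. Put
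\[
t=K\log T+O(1),\qquad n=\lfloor r_st\rfloor,\qquad H=e^{ht},\qquad\mathsf b=T^{-1/2}e^{(s-\Lambda/2)t}.
\]
Since $\mathsf b^2H=T^{-1}e^{2(s-s(\beta))t}$, we can fix $K\ge1/\Lambda$ so that
\begin{equation}\label{chooseK}
\mathsf bH^{1/2}\ge T^{A_*+3}.
\end{equation}
We then choose $\eps>0$ small. The notation $X\lessapprox Y$ means $X\le T^{C\eps}Y$ for large $T$, with $C$ independent of $\eps$.

Take $W$ from Lemma \ref{select}. By the pigeonhole principle, we can adjust the $O(1)$ term in $t$ so that $\gtrapprox H$ of the elements in part (ii) of that lemma satisfy $|d(\gamma)-t|\le c_1/8$.

Call a segment $c=[x,\gamma y]$, with $x,y\in O$, \emph{selected} if $\big||c|-t\big|\le c_1/2$ and $\int_cW\le4\eps t$. Lemma \ref{select}(i) bounds the integral of $W$ from below on every segment, so it is $O(\eps t)$ on each piece of a selected segment. Hence every such piece $c'$ satisfies
\begin{equation}\label{regular}
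\log\bar J(c')=\Lambda|c'|+O(\eps t).
\end{equation}
By \eqref{count}, the number of elements of $G$ of length $\ell+O(1)$ which satisfy \eqref{regular} is $\lessapprox e^{h\ell}$.

\subsection{Isolating the selected segments}
The segments between points of $O$ stay in a compact subset $\Omega_0$ of the interior of $\Omega$. Let $W_1$ be a cutoff, supported in the interior of $\Omega$ and equal to $1$ on $\Omega_0$. Let $(\phi_Q)$ be a nonnegative partition of unity near $\Omega_0$, with supports of diameter $\rho$, bounded overlap, and $\|\phi_Q\|_{C^k}\le C_k\rho^{-k}$. We use the metrics $e^fg$, where
\[
f=f_\xi+T^{-1}(w_1W_1+w_2W),\qquad f_\xi=T^{-1+\eps}\sum_Q\xi_Q\phi_Q,\qquad|\xi_Q|\le1,\quad|w|\le T^\eps .
\]
These functions tend to $0$ in $C^\infty$. By Lemma \ref{poly}, the new distance from $x$ to $\gamma y$ is
\[
|c|+\tfrac12\int_cf+O(T^{-2+3\eps}),\qquad c=[x,\gamma y],
\]
and the same bound holds for the derivatives of the remainder.

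Insert \eqref{had} in \eqref{series} and differentiate $n$ times in $\lambda$. By Cauchy's estimates, the error in \eqref{series} remains negligible, and the term $\gamma=1$ contributes $O(1)$ to $F_n$. The other terms of the kernel of $F_n(\omega)$ are
\begin{equation}\label{terms}
\psi(x)\psi(y)\,\frac{(ir_s|c|)^n}{n!}\,e^{-C_0|c|}\,\omega^{-1/2}J(c)^{-1/2}\,e^{i\omega(|c|+\frac12\int_cf)}\,\tilde a .
\end{equation}
Here $\tilde a-a_0$ is $O(T^{-1/2})$, together with its derivatives in $x$, $y$, $\xi$ and $\log\omega$. Each derivative in $w$ gains a factor $T^{-1/2}$.

The parameter $w$ enters the phase through $\frac{\omega}{2T}\langle w,u\rangle$, where $u=(|c|,\int_cW)$. Let
\[
\vartheta(u)=\vartheta_1(u_1-t)\,\vartheta_2(u_2/\eps t),
\]
where $\vartheta_1=1$ on $[-c_1/4,c_1/4]$ with support in $[-c_1/2,c_1/2]$, and $\vartheta_2=1$ on $[-2,3]$ with support in $[-3,4]$. Expand $\vartheta$ in a Fourier series:
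\[
\vartheta(u)=\sum_wk_w(\omega)\,e^{i\frac{\omega}{2T}\langle w,u\rangle},\qquad w\in(\log T)^{-2}\mathbb Z^2,\quad u=O(\log T).
\]
We have $\sum|k_w|=T^{o(1)}$, and the terms with $|w|>T^\eps$ are negligible.

Now form the sum over $|w|\le T^\eps$ of $k_w$ times the kernel of $F_n$ for the metric with parameters $(\xi,w)$. Replace $\tilde a$ by a Taylor polynomial in $w$ of high degree. The powers of $w$ then turn into derivatives of $\vartheta$. Up to an operator of norm $T^{o(1)}$, the result is
\[
\mathsf K(x,y)=\sum_\gamma e^{i\omega(|c|+\frac12\int_cf_\xi)}\,b_\gamma(x,y,\omega,\xi),
\]
where $b_\gamma$ vanishes unless $c$ is selected.

By Stirling's formula and \eqref{regular}, $b_\gamma$ and each of its derivatives in $x,y,\xi,\log\omega$ are $\lessapprox\mathsf b$, with an exponent $C\eps$ independent of the order. Moreover $|b_\gamma|\gtrapprox\mathsf b$ near $(o,o)$ for $\gtrapprox H$ elements $\gamma$. Finally, subadditivity of the rank gives
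\begin{equation}\label{rank}
\mathsf n(\mathsf K,T^{A_*+1})\le\sum_{|w|\le T^\eps}\mathsf n(F_n(\omega;\xi,w),T^{A_*}),
\end{equation}
and this sum has $\lessapprox1$ terms.

\subsection{Two moments}
Let $\omega/T\in[1,2]$ and the $\xi_Q\in[-1,1]$ be independent random variables with fixed smooth compactly supported densities.

\begin{lem}\label{moments}
We have $\ \E\Tr\mathsf K^*\mathsf K\gtrapprox\mathsf b^2H\ $ and $\ \E\Tr(\mathsf K^*\mathsf K)^2\lessapprox\mathsf b^4H^2T^{-D}$.
\end{lem}

\begin{proof}
The fourth moment is an integral over $x,x',y,y'$ of a sum over quadruples of selected segments
\[
e_1=[x,\gamma_1y],\quad e_2=[x',\gamma_2y],\quad e_3=[x',\gamma_3y'],\quad e_4=[x,\gamma_4y'].
\]
The phase is $\omega(\Psi+\frac12\nu(f_\xi))$, where
\[
\nu(\phi)=\int_{e_1}\phi-\int_{e_2}\phi+\int_{e_3}\phi-\int_{e_4}\phi,\qquad\Psi=\nu(1).
\]
There are polynomially many quadruples, so negligible terms can be discarded one by one.

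\emph{Step 1: non-stationary terms.} Suppose first that $\gamma_1\ne\gamma_2$. Apply Lemma \ref{cross} with $p_1=\gamma_1^{-1}x$, $p_2=\gamma_2^{-1}x'$ and $q=y$. The quantity $\bar J(z,y)$ is determined by $\gamma_1,\gamma_2$ up to a bounded factor. Each derivative in $y$ of $\exp(\frac i2\omega\nu(f_\xi))$ costs $T^{\eps+o(1)}$. By Lemma \ref{cross}(i), integration by parts in $y$ lets us assume that
\begin{equation}\label{long}
\bar J(z,y)\gtrsim T^{1-2\eps}.
\end{equation}
Now fix $x,x',y,y'$. Integration by parts in $\omega$, or in one of the $\xi_Q$, lets us assume that
\begin{equation}\label{balanced}
|\Psi|\le T^{-1+2\eps},\qquad|\nu(\phi_Q)|\le\rho^2\quad\text{for all }Q.
\end{equation}
We must show that $\lessapprox H^2T^{-D}$ quadruples remain.

\emph{Step 2: all the data except a common tail.} The lifts of $e_1$ and $e_2$ ending at $y$ pass within bounded distance of $z$ and then converge exponentially. After a further distance $\ell_0=C\sqrt{\log T}$ they are $\rho^5$-close. Let $e_1'$ and $e_2'$ be their parts before that point. Cutting them at distance $2\ell_0$ beyond $z$, write
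\[
\gamma_1=\alpha v,\qquad\gamma_2=\alpha'v,\qquad\ell=\lfloor d(v)\rfloor .
\]
Then $e_1'$ is $C\rho^5$-close to $[x,\alpha o]$.

The two tails contribute $O(\rho^4t)$ to each $\nu(\phi_Q)$. The segments $e_2'$ and $e_4$ enter $\nu$ with the same sign. Moreover, every piece of length $\rho$ of a segment gives mass at least $c\rho$ to some $\phi_Q$. So \eqref{balanced} forces $e_2'$ and $e_4$ to stay within $C\rho$ of the projection of $[x,\alpha o]\cup e_3$.

By Lemma \ref{shadow}, and since $e^{C\ell_0}=T^{o(1)}$, the pair $(\alpha,\gamma_3)$ determines $(\alpha',\gamma_4)$ up to $T^{o(1)}$ choices. For a given $\ell$, there are therefore $\lessapprox e^{h(t-\ell)}H$ choices of $(\alpha,\alpha',\gamma_3,\gamma_4)$.

\emph{Step 3: the common tail.} Fix these data and translate so that $p_1=\alpha^{-1}x$ and $p_2=\alpha'^{-1}x'$. Then $\Psi=\varphi(vy)+\text{const}$. Let $q=vy$ and $q'=v'y$ correspond to two remaining quadruples, so that $|\varphi(q)-\varphi(q')|\le2T^{-1+2\eps}$.

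The segments $[z,q]$ and $[z,q']$ stay within bounded distance of each other up to the point $z'$ of Lemma \ref{cross}(ii). By construction, $d(z,z')\geq\ell_0$. If $z'$ is within bounded distance of $q$ or $q'$, use \eqref{long}. Otherwise use Lemma \ref{cross}(ii). In both cases $\bar J(z,z')\gtrsim T^{1-2\eps}$.

Thus all the segments $[z,q']$ pass within bounded distance of one point $z_0\in[z,q]$ with $\bar J(z,z_0)\asymp T^{1-2\eps}$. By \eqref{regular}, $d(z,z_0)=\Lambda^{-1}\log T+O(\eps t)$. The part beyond $z_0$ also satisfies \eqref{regular}. So the number of possible $v$ is
\[
\lessapprox e^{h(\ell-\Lambda^{-1}\log T)}=e^{h\ell}T^{-D}.
\]
Multiplying by the count of Step 2 and summing over $\ell$ gives the required bound.

\emph{Step 4: the other terms.} If $\gamma_1=\gamma_2\neq\gamma_4$, reverse time and argue in the same way with $e_1$ and $e_4$, which share the endpoint $x$. If $\gamma_1=\gamma_2=\gamma_4$, then \eqref{balanced} places $e_3$ within $C\rho$ of $e_2\cup e_4$. By Lemma \ref{shadow} there are $\lessapprox H$ such terms, and $H\lessapprox H^2T^{-D}$ because $K\Lambda\geq1$. This proves the second estimate.

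In the second moment, the diagonal terms are nonnegative and contribute $\gtrapprox\mathsf b^2H$. Steps 1 to 3, with $x'=x$ and without $e_3$ and $e_4$, bound the other terms by $\lessapprox\mathsf b^2HT^{-D}$. Since $D>0$ and $\eps$ is small, the first estimate follows.
\end{proof}

\subsection{End of the proof}
The derivatives of order $k$ of the kernel $\mathsf K$ are $O(T^{C+k})$. Its singular values of index larger than $T^3$ are therefore negligible. It follows that the singular values below $\mathsf bH^{1/2}T^{-2}$ contribute $O(\mathsf b^2H/T)$ to $\Tr\mathsf K^*\mathsf K$. By \eqref{chooseK}, the Cauchy--Schwarz inequality and Lemma \ref{moments},
\[
\E\,\mathsf n(\mathsf K,T^{A_*+1})\ \gtrsim\ \frac{(\E\Tr\mathsf K^*\mathsf K)^2}{\E\Tr(\mathsf K^*\mathsf K)^2}\ \gtrapprox\ T^D .
\]
By \eqref{rank}, there are $\xi$ and $w$ such that
\[
\int_T^{2T}\mathsf n(F_n(\omega;\xi,w),T^{A_*})\,d\omega\gtrapprox T^{1+D}.
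\]
Let $f_T$ be the corresponding function $f$, and let $\mathcal T$ be the intersection of $[T,2T]$ with a suitable translate of $\mathbb Z$. Taking $\eps$ small in terms of $D-x$ proves Proposition \ref{propB}. \qed

\begin{thebibliography}{99}\small
\bibitem{An} N. Anantharaman, Spectral deviations for the damped wave equation, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{Be} P. B\'erard, On the wave equation on a compact Riemannian manifold without conjugate points, \emph{Math. Z.} 155 (1977).
\bibitem{Bog} E. Bogomolny, Semiclassical quantization of multidimensional systems, \emph{Nonlinearity} 5 (1992).
\bibitem{BFRZ} J.-F. Bony, S. Fujii\'e, T. Ramond, M. Zerzeri, Counter-examples to the fractal Weyl law for semiclassical resonances, arXiv:2512.03773.
\bibitem{BR} R. Bowen, D. Ruelle, The ergodic theory of Axiom A flows, \emph{Invent. Math.} 29 (1975).
\bibitem{CP} Y. Chaubet, V. Petkov, Dynamical zeta functions for billiards, arXiv:2201.00683.
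\bibitem{Ch} T. Christiansen, Several complex variables and the distribution of resonances in potential scattering, \emph{Comm. Math. Phys.} 259 (2005).
\bibitem{Cu} T. Cunningham, Improved fractal Weyl bounds matching improved spectral gaps for hyperbolic surfaces and open quantum maps, arXiv:2602.20392.
\bibitem{Dy} S. Dyatlov, Improved fractal Weyl bounds for hyperbolic manifolds, with an appendix by D. Borthwick, S. Dyatlov and T. Weich, \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem{DG} S. Dyatlov, J. Galkowski, Fractal Weyl laws and wave decay for general trapping, \emph{Nonlinearity} 30 (2017).
\bibitem{DZ} S. Dyatlov, M. Zworski, \emph{Mathematical theory of scattering resonances}, AMS, 2019.
\bibitem{GT} S. Goreinov, E. Tyrtyshnikov, The maximal-volume concept in approximation by low-rank matrices, \emph{Contemp. Math.} 280 (2001).
\bibitem{GLZ} L. Guillop\'e, K. Lin, M. Zworski, The Selberg zeta function for convex co-compact Schottky groups, \emph{Comm. Math. Phys.} 245 (2004).
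\bibitem{GZ} L. Guillop\'e, M. Zworski, The wave trace for Riemann surfaces, \emph{Geom. Funct. Anal.} 9 (1999).
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators}, vols. I and III, Springer.
\bibitem{JN} D. Jakobson, F. Naud, On the critical line of convex co-compact hyperbolic surfaces, \emph{Geom. Funct. Anal.} 22 (2012).
\bibitem{Ka} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).
\bibitem{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge, 1995.
\bibitem{LSZ} W. Lu, S. Sridhar, M. Zworski, Fractal Weyl laws for chaotic open systems, \emph{Phys. Rev. Lett.} 91 (2003).
\bibitem{Na} F. Naud, Density and location of resonances for convex co-compact hyperbolic surfaces, \emph{Invent. Math.} 195 (2014).
\bibitem{NS} S. Nonnenmacher, E. Schenck, Resonance distribution in open quantum chaotic systems, \emph{Phys. Rev. E} 78 (2008).
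\bibitem{NSZ} S. Nonnenmacher, J. Sj\"ostrand, M. Zworski, Fractal Weyl law for open quantum chaotic maps, \emph{Ann. of Math.} 179 (2014).
\bibitem{NZ} S. Nonnenmacher, M. Zworski, Quantum decay rates in chaotic scattering, \emph{Acta Math.} 203 (2009).
\bibitem{PT} J. Palis, F. Takens, \emph{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge, 1993.
\bibitem{PPS} F. Paulin, M. Pollicott, B. Schapira, Equilibrium states in negative curvature, \emph{Ast\'erisque} 373 (2015).
\bibitem{Pe} V. Petkov, Lower bounds on the number of scattering poles for several strictly convex obstacles, \emph{Asymptot. Anal.} 30 (2002).
\bibitem{Sc} E. Schenck, Resonances near the real axis for manifolds with hyperbolic trapped sets, arXiv:1806.06745.
\bibitem{SR} M. Sieber, K. Richter, Correlations between periodic orbits and their r\^ole in spectral statistics, \emph{Phys. Scr.} T90 (2001).
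\bibitem{Sj90} J. Sj\"ostrand, Geometric bounds on the density of resonances for semiclassical problems, \emph{Duke Math. J.} 60 (1990).
\bibitem{Sj00} J. Sj\"ostrand, Asymptotic distribution of eigenfrequencies for damped wave equations, \emph{Publ. RIMS} 36 (2000).
\bibitem{Sj09} J. Sj\"ostrand, Eigenvalue distribution for non-self-adjoint operators with small multiplicative random perturbations, \emph{Ann. Fac. Sci. Toulouse} 18 (2009).
\bibitem{SZ} J. Sj\"ostrand, M. Zworski, Fractal upper bounds on the density of semiclassical resonances, \emph{Duke Math. J.} 137 (2007).
\bibitem{So} L. Soares, Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay, arXiv:2610.17276.
\bibitem{Va} L. Vacossin, Improved fractal Weyl upper bound in obstacle scattering, arXiv:2301.11077.
\end{thebibliography}

\end{document}
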